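\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,bm}

\newtheorem{thm}{Theorem}
\newtheorem{crl}{Corollary}
\newtheorem{cnj}{Conjecture}
\newtheorem{prp}{Proposition}
\newtheorem{lmm}{Lemma}
\newtheorem{rmk}{Remark}
\newtheorem{dfn}{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\oq}{\overline{\mathbb Q}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fP}{\mathfrak P}
\newcommand{\one}{\mathbf 1}
\newcommand{\x}{\mathbf x}
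\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nm}{N}

\title{On the ratios of multiple gamma functions to the $p$-adic analogues at an arbitrary split place}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Yoshida's class invariant $X(c,\iota)$ of a totally real field $F$ and its $p$-adic analogue $X_p(c,\iota)$ are built from classical and $p$-adic multiple gamma functions.
Kashio proved algebraicity results for the sums of these invariants over a fiber of the Artin map of $H/F$, when a real place splits completely in $H$.
We extend his theorem to every place of $F$, finite or infinite.
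The essential case is a conjecture of Kashio and Yoshida, which expresses the $p$-adic logarithm of a Gross-Stark unit, without a local norm, by multiple gamma values.
We prove it for all primes $p$ and all characters, including the characters of $F(\mu_{p^\infty})/F$ which the theorem of Dasgupta and Kakde excludes.
For this we construct a $p$-adic Hilbert modular form whose constant term is given by the gamma values.
\end{abstract}

\section{Introduction}

Throughout, $F$ is a totally real field of degree $n$, with ring of integers $\cO$ and group of totally positive units $E_+$.
For an integral ideal $\ff$, let $C_\ff$ and $H_\ff$ be the narrow ray class group and the narrow ray class field modulo $\ff$.
We fix embeddings of $\oq$ into $\C$ and into each $\C_p$.
An embedding $\iota\colon F\to\oq$ then determines a real place, again written $\iota$, and a prime ideal $\fp_\iota$ above $p$.

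Yoshida \cite{Yo} attached to $c\in C_\ff$ and $\iota$ an invariant $X(c,\iota)$, made from logarithms of Barnes' multiple gamma functions, such that $\zeta'(0,c)=\sum_\iota X(c,\iota)$.
For $\fp_\iota\mid\ff$, Kashio and Yoshida \cite{KY} introduced a $p$-adic analogue $X_p(c,\iota)$.
Let $c_{\iota_0}\in C_\ff$ be the complex conjugation at $\iota_0$.
Our starting point is the following theorem of Kashio, whose Archimedean half goes back to \cite{Ka1}.

\begin{thm}[{\cite[Theorem 4]{Ka2}}]\label{old}
For $c\in C_\ff$ and a real place $\iota_0$, there are $u\in E_+$ and $m\in\mathbb N$ such that
\begin{align*}
X(c,\iota)+X(cc_{\iota_0},\iota)&=\tfrac1m\log\iota(u) &&(\iota\neq\iota_0),\\
X_p(c,\iota)+X_p(cc_{\iota_0},\iota)&=\tfrac1m\log_p\iota(u) &&(\fp_\iota\mid\ff).
\end{align*}
\end{thm}

For an intermediate field $H$ of $H_\ff/F$ and $\sigma\in\Gal(H/F)$, let $X(\sigma,\iota)$ and $X_p(\sigma,\iota)$ be the sums of $X(c,\iota)$ and $X_p(c,\iota)$ over the classes $c\in C_\ff$ with Artin symbol $\sigma$.
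Theorem \ref{old} describes these sums when a real place splits completely in $H$.
Our main result allows the place to be finite as well.

\begin{thm}\label{main}
Let $v$ be a real place of $F$ or a prime ideal dividing $\ff$, and assume that $v$ splits completely in $H$.
For each $\sigma\in\Gal(H/F)$ there are $m\in\mathbb N$ and a totally positive $u\in F$, which is a unit at every finite place other than $v$, with the following properties for all $p$ and $\iota$.
\begin{enumerate}
\item[(i)] If $\iota\neq v$, then $X(\sigma,\iota)=\frac1m\log\iota(u)$.
\item[(ii)] If $\fp_\iota\mid\ff$ and $\fp_\iota\neq v$, then $X_p(\sigma,\iota)=\frac1m\log_p\iota(u)$.
\item[(iii)] If $\fp_\iota=v$, then
\[
X_p(\sigma,\iota)=\frac1m\log_p\iota(u)-\frac1h\sum_{\tau\in\Gal(H/F)}\zeta_{\ff_0}(0,\tau^{-1})\log_p\tilde\iota(\alpha^{\sigma\tau}).
\]
\end{enumerate}
Here $\ff_0$ is the prime-to-$v$ part of $\ff$, and $\zeta_{\ff_0}(s,\tau)$ is the partial zeta function of $H/F$ formed with the ideals prime to $\ff_0$.
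The embedding $\tilde\iota\colon H\to\C_p$ extends $\iota$, it determines a prime ideal $\fP$ of $H$, and $\fP^h=(\alpha)$ with $h\in\mathbb N$.
\end{thm}

Parts (i) and (ii) follow quickly from Theorem \ref{old} and known distribution relations.
The substance is part (iii), which amounts to a conjecture of Kashio and Yoshida.
Let $[\ ]_p$ be the $\oq$-linear map which sends $\log\beta$ to $\log_p\beta$ for $\beta\in\oq^\times$; it is well defined by Baker's theorem.
Let $\chi$ be a character of $C_\fn$ with $\fp_\iota\nmid\fn$ and $\chi(\fp_\iota)=1$, and put
\begin{equation}\label{Y}
Y_p(\chi,\iota):=\sum_{c\in C_{\fn\fp_\iota}}\chi(c)X_p(c,\iota)-\Big[\sum_{c\in C_{\fn\fp_\iota}}\chi(c)X(c,\iota)\Big]_p .
\end{equation}
We write $L(s,\chi)$ for the Hecke $L$-function without the Euler factors at $\fn$.

\begin{cnj}[{\cite[Conjecture A$'$]{KY}, \cite[Conjecture 3, Proposition 6]{Ka2}}]\label{KYc}
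Assume that $\chi$ is totally odd. Let $K$ be the CM-field cut out by $\chi$, and take $\tilde\iota,\alpha,h$ as above for $H=K$. Then
\begin{equation}\label{KYf}
Y_p(\chi,\iota)=-\frac{L(0,\chi)}{h}\sum_{\sigma\in\Gal(K/F)}\chi(\sigma)\log_p\tilde\iota(\alpha^\sigma).
\end{equation}
\end{cnj}

\begin{thm}\label{KYt}
Conjecture \ref{KYc} holds for all $F$, $p$, $\iota$ and $\chi$.
\end{thm}

Let us compare this with earlier work.
The rank one Gross-Stark conjecture, proved in \cite{DDP,Ve} (see \cite{DKV} for arbitrary rank), concerns only the local norm of $\alpha^\sigma$ to $\Q_p$.
Dasgupta \cite{Da} conjectured a formula without the norm, and Kashio \cite{Ka3} identified the logarithm of Dasgupta's expression with a combination of the values $Y_p$.
Dasgupta and Kakde \cite[Theorem 1.6]{DK} proved Dasgupta's formula for a CM-field $H$, up to a root of unity, under the assumption
\begin{equation}\label{star}
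p \text{ is odd and } H\cap F(\mu_{p^\infty}) \text{ is totally real}.
\end{equation}
Honnor \cite{Ho} developed the same strategy further, to control the root of unity and to weaken the hypotheses; see also \cite{DHS}.
That strategy deduces the formula from Gross' integral conjecture by means of auxiliary primes $\fq$ which split in $F(\mu_{p^k})$ and satisfy $\chi(\fq)\neq1$.
There are no such primes when $\chi$ factors through $\Gal(F(\mu_p)/F)$.
For example, this happens when $p=3$, $\sqrt6\in F$ and $K=F(\sqrt{-3})$.
We know of no earlier proof which covers these characters in general.
Our proof treats all characters in the same way, and it does not use \cite{DK}.

The idea is as follows.
To each continuous homomorphism $\lambda$ from $F_{\fp_\iota}^\times$ to the additive group of a $p$-adic field we attach a number $\Theta(\lambda)$, which recovers $L(0,\chi)$ for $\lambda=\ord$ and $Y_p(\chi,\iota)$ for $\lambda=\log_p\circ\,\iota$.
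If $a_\nu$ are the coefficients of a suitable Eisenstein series of weight one, we show that
\[
\Theta(\lambda)+\sum_{\nu\gg0}\lambda(\nu)a_\nu q^\nu
\]
is a $p$-adic Hilbert modular form, although $\lambda$ need not come from a global character.
When $\Theta(\lambda)=0$, Ribet's method applied to this form gives $\sum_\sigma\chi(\sigma)\lambda(\alpha^\sigma)=0$.

\begin{rmk}
Several ingredients are borrowed.
The definition of $\Theta(\lambda)$ follows Spie{\ss} \cite{Sp} and Charollois-Dasgupta-Greenberg \cite{CDG}.
Fourier coefficients involving $\log_p\nu$ occur in the work of Darmon-Pozzi-Vonk \cite{DPV} on real quadratic fields.
Our modular form extends Katz's Eisenstein measure \cite{Kz}. We obtain it from equivariant coherent cohomology, in the spirit of Kings-Sprang \cite{KS} and of \cite{BHYY}, but with $p$-units acting and with torsion coefficients.
The argument with Galois representations and Fitting ideals in \S\ref{ribet} is modeled on \cite{DDP,DKV,DK}.
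\end{rmk}

The paper is organized as follows.
In \S2 we collect the known properties of $X$ and $X_p$.
In \S3 we define $\Theta(\lambda)$ and relate it to $Y_p$.
In \S4 we prepare some facts on $p$-adic Hilbert modular forms, and in \S5 we construct the form above.
Theorems \ref{main} and \ref{KYt} are proved in \S6.

\section{The class invariants $X(c,\iota)$, $X_p(c,\iota)$}

For positive algebraic numbers $z$ and $\bm v=(v_1,\dots,v_r)$, put
\[
\zeta(s,\bm v,z):=\sum_{m_1,\dots,m_r\ge0}(z+m_1v_1+\dots+m_rv_r)^{-s},\qquad \log\Gamma(z,\bm v):=\zeta'(0,\bm v,z).
\]
If $|z|_p>|v_i|_p$ for all $i$, there is a $p$-adic function $\zeta_p(s,\bm v,z)$ with value $(\langle z\rangle/z)^k\zeta(-k,\bm v,z)$ at each $s=-k\le0$, where $\langle z\rangle$ is the principal unit part of $z$.
Put $L\Gamma_p(z,\bm v):=\zeta_p'(0,\bm v,z)$.
The number $\zeta(0,\bm v,z)$ is algebraic, and for algebraic $\beta>0$ we have \cite[Proposition 3]{Ka2}
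\begin{equation}\label{scale}
\begin{aligned}
\log\Gamma(\beta z,\beta\bm v)&=\log\Gamma(z,\bm v)-\zeta(0,\bm v,z)\log\beta,\\
L\Gamma_p(\beta z,\beta\bm v)&=L\Gamma_p(z,\bm v)-\zeta(0,\bm v,z)\log_p\beta .
\end{aligned}
\end{equation}

\begin{dfn}
Let $D$ be a Shintani domain, that is, a fundamental domain for $E_+$ in the positive orthant of $F\otimes\R=\R^n$ which is a finite union of rational open simplicial cones.
For $c\in C_\ff$ choose an integral ideal $\fa_c$ with $\fa_c\ff$ in the narrow ideal class of $c$.
The series $\sum\iota(z)^{-s}$, taken over the $z\in D\cap F$ for which $z\fa_c\ff$ is an integral ideal in $c$, is a finite sum of functions $\zeta(s,\bm v,z)$.
Let $G(c,\iota)$ and $G_p(c,\iota)$ be the corresponding sums of values of $\log\Gamma$ and $L\Gamma_p$. Then
\[
X=G+W+V,\qquad X_p=G_p+[W+V]_p,
\]
where the correction term $W+V$ is the $\oq$-linear combination of logarithms of algebraic numbers given in \cite[\S4]{Ka2}.
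\end{dfn}

The correction term cancels in (\ref{Y}). Apart from this, we use only the following facts.

\begin{prp}\label{known}
\begin{enumerate}
\item[(i)] {\rm\cite[Lemmas 1, 4]{Ka2}} A change of $D$ and $\fa_c$ adds $\frac1m\log\iota(u)$ to $X(c,\iota)$ and $\frac1m\log_p\iota(u)$ to $X_p(c,\iota)$, where $u\in E_+$ and $m$ do not depend on $\iota$ or $p$.
\item[(ii)] {\rm\cite[(5.8), (5.9)]{KY}, \cite[Proposition 1]{Ka4}} Let $\fq$ be a prime ideal and $c\in C_\ff$.
For suitable choices of the auxiliary ideals, the sum of $X(\tilde c,\iota)$ over the classes $\tilde c\in C_{\ff\fq}$ above $c$ equals $X(c,\iota)$ if $\fq\mid\ff$, and equals
\[
X(c,\iota)-X(c[\fq]^{-1},\iota)+\frac{\zeta(0,c[\fq]^{-1})}{h_+}\log\iota(\pi_\fq)
\]
otherwise. Here $h_+=|C_{(1)}|$, and $\pi_\fq$ is a fixed totally positive generator of $\fq^{h_+}$.
If $\fp_\iota\mid\ff$, the same holds with $X_p$ and $\log_p$.
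\item[(iii)] {\rm\cite[Proposition 5, Lemma 5]{Ka2}} The number $Y_p(\chi,\iota)$ is well defined and independent of $D$ and $\fa_c$. It does not change if $\fn\fp_\iota$ is replaced by $\fn\fp_\iota^k$ in {\rm(\ref{Y})}.
Enlarging $\fn$ multiplies $Y_p(\chi,\iota)$ and $L(0,\chi)$ by the same Euler factors.
\item[(iv)] {\rm\cite[Theorem 5]{Ka2}} If $\chi$ is not totally odd, then $Y_p(\chi,\iota)=0$.
\end{enumerate}
\end{prp}

For $F=\Q$, the number $Y_p(\chi,\iota)$ is the derivative at $0$ of a $p$-adic $L$-function \cite[Theorems 2, 3]{Ka2}, so (\ref{KYf}) is the Gross-Stark formula \cite{DKV}.
Until the end of \S\ref{ribet} we assume that $n\ge2$.

\section{Shintani cones and $p$-adic measures}

\subsection{Notation}

Fix $\iota$, $\fp=\fp_\iota$, and $\chi,K$ as in Conjecture \ref{KYc}.
Let $\fp_1=\fp,\fp_2,\dots,\fp_r$ be the primes above $p$ which split completely in $K$.
By Proposition \ref{known}-(iii) we may assume the following about the modulus $\fn$: it is divisible by all other primes above $p$, by at least one prime not above $p$, and by no prime which splits completely in $K$.
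Then $L(0,\chi)\neq0$.

Let $N\ge4$ be an integer prime to $p$ and divisible by the prime-to-$p$ part of $\fn$.
Let $\fl$ be a prime ideal of prime norm $\ell\nmid Np$.
Let $\Omega\subset\C_p$ be a finite extension of $\Q_p$ containing $\iota(F)$, $\mu_\ell$ and the values of $\chi$.

We write $\A$ for the finite adeles of $F$, $\varpi_\fq$ for a uniformizer at $\fq$, and $(t)$ for the ideal of $t\in\A^\times$.
We view $\chi$ as a character of $\A^\times$, with $\chi(\varpi_\fq)=\chi(\fq)$ for $\fq\nmid\fn$ and $\chi(b)=\sgn\Nm b$ for $b\in F^\times$.
Put $\phi:=\prod_{\fq\neq\fp}\phi_\fq$, where
\[
\phi_\fq:=\chi^{-1}\one_{\cO_\fq^\times}\quad(\fq\mid\fn),\qquad
\phi_\fl:=\one_{\cO_\fl}-\ell\,\one_{\fl\cO_\fl},\qquad
\phi_\fq:=\one_{\cO_\fq}\quad(\text{otherwise}).
\]
Let $\mathcal T\subset\A^\times$ be a set of representatives of $C_{(1)}$ whose components at the primes dividing $Np\ell$ are $1$.
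For $t\in\mathcal T$ and $b\in F$ put $\phi_t(b):=\chi(t)\phi(tb)$.

Let $\gamma_1,\dots,\gamma_{n-1}$ be a basis of $E':=\{\epsilon\in E_+\mid\epsilon\equiv1\bmod N\ell\fn\}$.
Let $\gamma_n=\pi\equiv1\bmod N\ell\fn$ be a totally positive generator of $\fp^e$, for some $e\ge1$.
The functions $\phi_t$ are invariant under $\Delta:=\langle\gamma_1,\dots,\gamma_n\rangle\cong\Z^n$.
Put $c_0:=e[E_+:E']$.

\subsection{Cones}

Let $Q_j:=\Z[\Delta^{j+1}]$, with the usual boundary $\partial$, be the standard free resolution of the $\Delta$-module $\Z$.
Let $e_1$ be the first coordinate vector of $F\otimes\R=\R^n$. It lies in no rational hyperplane, and $\Delta$ preserves its direction.

\begin{dfn}
For $C=[v_0,\dots,v_{n-1}]\in Q_{n-1}$, put $C^\pm(b):=\sgn\det(v_0,\dots,v_{n-1})$ if $b\pm\delta e_1$ lies in the cone spanned by the $v_i$ for all small $\delta>0$, and put $C^\pm(b):=0$ otherwise. We extend this linearly to $Q_{n-1}$.
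\end{dfn}

The function $C^\pm$ is a combination of characteristic functions of rational open cones, and $(\gamma C)^\pm(\gamma b)=C^\pm(b)$.
It vanishes if $C$ is a boundary, because an $(n+1)$-dimensional polyhedral chain in $\R^n$ is zero.
Consider the triangulated cubes
\[
\square(\delta_1,\dots,\delta_j):=\sum_{w\in\mathfrak S_j}\sgn(w)\,[1,\delta_{w(1)},\delta_{w(1)}\delta_{w(2)},\dots,\delta_1\cdots\delta_j],
\]
and put $D_i:=\pm(-1)^{i-1}\square(\gamma_1,\dots,\widehat{\gamma_i},\dots,\gamma_n)$ with a common sign.
Then $\sum_i(\gamma_i-1)D_i=\pm\partial\,\square(\gamma_1,\dots,\gamma_n)$.
The cube $D_n$ defines a homotopy equivalence from $\R^{n-1}/\Z^{n-1}$ to $\R_{>0}^n/\R_{>0}E'$, which has degree $\pm1$ (compare \cite{CDG}).
So for the right choice of the common sign we have, for both perturbations,
\begin{equation}\label{cones}
\sum_{i=1}^n(\gamma_iD_i-D_i)^\pm=0,\qquad \sum_{\epsilon\in E'}D_n^\pm(\epsilon b)=1\quad(b\gg0).
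\end{equation}

\subsection{The invariant $\Theta(\lambda)$}

For $C\in Q_{n-1}$ and a locally constant function $w\colon F_\fp\to\oq$ with compact support, put
\[
\zeta(s,C,w):=\sum_{t\in\mathcal T}\sum_{b\in F}C^+(b)\phi_t(b)w(b)\iota(b)^{-s},\qquad\mu_C(w):=\zeta(0,C,w).
\]
On $\cO_\fl$ we have $\phi_\fl=-\sum_\xi\xi$, where $\xi$ runs over the nontrivial additive characters of $\cO/\fl$. Accordingly we write $\phi_t=\sum_\xi\phi_{t,\xi}$.
Let $C=[v_0,\dots,v_{n-1}]$, and let $M'$ be a sufficiently divisible positive integer prime to $\ell$.
Define $\Pi^+$ like $C^+$, with the parallelepiped spanned by the $M'v_i$ in place of the cone.
By the formula of Cassou-Nogu\`es (\cite{CN}; see \cite[Lemmas 2--4]{Ka3}),
\begin{equation}\label{CN}
\mu_C(w)=\sum_{t,\xi}(1-\xi(M'))^{-n}\sum_{b\in F}\Pi^+(b)\phi_{t,\xi}(b)w(b).
\end{equation}
The same references give three more facts. The value at $s=0$ does not change if $\iota(b)$ is replaced by $\Nm b$; the distribution $\mu_C$ is an $\cO_\Omega$-valued measure on $F_\fp$; and $\mu_C(w\iota^k)=\zeta(-k,C,w)$ for $k\ge0$.
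Put $G(C,w):=\zeta'(0,C,w)$. If $w(0)=0$, let $G_p(C,w)$ be the corresponding combination of values of $L\Gamma_p$. By interpolation,
\begin{equation}\label{Gp}
G_p(C,w)=-\mu_C(w\cdot\log_p\iota).
\end{equation}

\begin{dfn}
For a continuous homomorphism $\lambda\colon F_\fp^\times\to\Omega$ put $w_\lambda:=\lambda\one_{\cO_\fp}$.
We write $(\gamma w)(b):=w(\gamma b)$. The function $\gamma w_\lambda-w_\lambda$ extends continuously to $F_\fp$, and we define
\[
\Theta(\lambda):=\sum_{i=1}^n\mu_{D_i}(\gamma_iw_\lambda-w_\lambda).
\]
\end{dfn}

\begin{prp}\label{Theta}
Put $c_1:=c_0(1-\ell\chi(\fl))\neq0$. Then
\[
\Theta(\ord_\fp)=c_1L(0,\chi),\qquad\Theta(\log_p\circ\,\iota)=-c_1Y_p(\chi,\iota).
\]
\end{prp}

\begin{proof}
For $\lambda=\ord_\fp$ only $i=n$ contributes, and $\pi w_\lambda-w_\lambda=\sum_{j=0}^{e-1}\one_{\fp^{-j}\cO_\fp}$.
We compute $\mu_{D_n}$ with $\Nm b$ in place of $\iota(b)$.
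By (\ref{cones}) and $\chi(\fp)=1$, each $j$ contributes $[E_+:E'](1-\ell\chi(\fl))L(0,\chi)$.

Now let $\lambda=\log_p\circ\,\iota$, $w_0:=\one_{\cO_\fp}$ and $w_1:=\pi w_0-w_0$.
We have $\zeta(s,\gamma C,w)=\iota(\gamma)^{-s}\zeta(s,C,\gamma w)$. Hence the first relation in (\ref{cones}) gives
\[
G(D_n,w_1)=\sum_i\mu_{D_i}(\gamma_iw_0)\log\iota(\gamma_i).
\]
Since $\gamma w_\lambda-w_\lambda=\lambda\cdot(\gamma w_0-w_0)+\lambda(\gamma)\,\gamma w_0$, this and (\ref{Gp}) give
\[
G_p(D_n,w_1)-[G(D_n,w_1)]_p=-\Theta(\lambda).
\]
By (\ref{scale}), the left side does not change if we multiply the numbers $b$ lying in one rational cone by a totally positive element of $F$, keeping their coefficients.
We cut $D_n^+$ along the translates of a Shintani domain $D$ and move the pieces into $D$. By (\ref{cones}), this replaces $D_n^+$ by $[E_+:E']\one_D$.
Next we split the sum according to $j=-\ord_\fp b\in\{1,\dots,e\}$ and to the two terms of $\phi_\fl$.
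Each part is $1$ or $-\ell\chi(\fl)$ times the sum occurring in (\ref{Y}), formed with $\fa_c\fn\fp=(t)\fp^j$ or $(t)\fp^j\fl^{-1}$.
A further scaling by a rational number makes the $\fa_c$ integral.
So the left side is $c_1Y_p(\chi,\iota)$.
\end{proof}

\section{$p$-adic Hilbert modular forms}

\subsection{Definitions and standard facts}

A classical form of weight $k$ is a function $f(\tau,g)$ on $\mathfrak H^n\times GL_2(\A)$, holomorphic in $\tau$ and right invariant under an open subgroup, such that
$f(\gamma\tau,\gamma g)=\Nm(c\tau+d)^kf(\tau,g)$ for all $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in GL_2(F)$ with $\det\gamma\gg0$.
It is determined by the series
\[
f_y:=f\left(\tau,\left(\begin{smallmatrix}y&0\\0&1\end{smallmatrix}\right)\right)=a_0(y,f)+\sum_{\nu\gg0}a(\nu y,f)q^\nu\qquad(y\in\A^\times).
\]
Let $\fd$ be the different of $F$. Level $M$ refers to the group of matrices with $a,d\in1+M\widehat\cO$, $b\in\fd^{-1}\widehat\cO$, $c\in M\fd\widehat\cO$ and determinant in $\widehat\cO^\times$.
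We take the forms with algebraic coefficients and extend scalars to $\C_p$.

\begin{dfn}
Let $\cV$ be the completion of the sum of the spaces of weight $k\ge3$ and level $N\ell p^j$ $(j\ge1)$, for the supremum norm on the coefficients $a_0(y,f)$ and $a(y,f)$.
\end{dfn}

We use the following standard facts. They hold for every $p$, ramified in $F$ or not.

\medskip
\noindent\emph{The Igusa tower} \cite[\S\S4, 5]{DR}, \cite[Chapter I]{Kz}, \cite{DP}.
Let $I_{j,m}(\fc)$ be the moduli scheme over $\Z/p^m$ of $\fc$-polarized Hilbert-Blumenthal abelian varieties with an embedding of $\mu_{N\ell p^j}\otimes\fd^{-1}$; we extend its scalars freely.
It is smooth with geometrically irreducible special fiber. A function on it is determined by its $q$-expansion, whose exponents lie in $\fc^{-1}$.
If $f\in\cV$ and $\|f\|\le1$, then $f_y\bmod p^m$ is the expansion of a function on $I_{j,m}((y))$ for large $j$.
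By the $q$-expansion principle, translation by the prime-to-$p$ part $G^p$ of $GL_2(\A)$ preserves the norm.

For $d\in\Z_p^\times$, multiplying the $p$-part of the embedding by $d$ defines an isometry $\langle d\rangle$ of $\cV$.
It commutes with the Hecke operators below, and it fixes every $f$ whose series $f_y$ are all constant.

\medskip
\noindent\emph{Hecke operators.}
There are commuting operators of norm at most $1$ on $\cV$, namely $T_\fq,S_\fq$ for $\fq\nmid N\ell p$, and $U_t$ for $0\neq t\in\cO_\fq$ with $\fq\mid N\ell p$.
The coefficient $a(y,f)$ vanishes unless $y$ is integral, and for integral $y$
\[
a(y,T_\fq f)=a(y\varpi_\fq,f)+a(y\varpi_\fq^{-1},S_\fq f),\qquad a(y,U_tf)=a(ty,f).
\]
Also $a_0(y,U_tf)=a_0(ty,f)$.
We write $V_\fq$ for translation by $\mathrm{diag}(\varpi_\fq^{-1},1)$.

\medskip
\noindent\emph{Galois representations} \cite{Wi,Hi}.
Let $\cG$ be the Galois group of the maximal extension of $F$ unramified outside $N\ell p\infty$.
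The reciprocity map is normalized to send uniformizers to arithmetic Frobenius elements.
A classical eigenform $f$ has a totally odd two-dimensional representation $\rho_f$ of $\cG$, in which $\mathrm{Frob}_\fq$ has as trace and determinant the eigenvalues of $T_\fq$ and $S_\fq$. It is irreducible if $f$ is cuspidal.
The image of $\lim U_p^{j!}$ on classical cusp forms is spanned by eigenforms $f$ with $U_tf=\eta_f(t)f$ for $t\in\cO_\fq$, $\fq\mid p$, where $\eta_f$ is a unit-valued character.
The restriction of $\rho_f$ to the decomposition group $\cG_\fq$ has $\eta_f|_{F_\fq^\times}$ as a quotient.

The traces and determinants of the $\rho_f(g)$ define operators $\tr(g),\det(g)$ on classical forms.
By Chebotarev's theorem they have norm at most $1$. So they extend to $\cV$, and they depend continuously on $g$ on each vector.

\medskip
\noindent\emph{Constant terms.}
For $f\in\cV$ let $\ct(f)$ be the bounded function $g\mapsto a_0(1,gf)$ on $G^p$.
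It records the constant terms at all cusps of the Igusa tower, since these cusps are the $G^p$-translates of the standard ones.
A classical form is a sum of a cusp form and of Eisenstein eigenforms.
If $f$ is an Eisenstein eigenform, then $\rho_f=\psi_1\oplus\psi_2$, where $\psi_1$ is the summand of finite order, and $\varphi=\ct(f)$ satisfies
\begin{equation}\label{ind}
\varphi\left(\left(\begin{smallmatrix}t_1&*\\0&t_2\end{smallmatrix}\right)g\right)=\psi_1(t_1)\psi_2(t_2)|t_2|^{-1}\varphi(g).
\end{equation}
Left translations are isometries. Hence $\psi_1,\psi_2$ extend to commuting isometric actions of $\cG$ on the closure $\mathcal I$ of $\ct(\cV)$, and (\ref{ind}) holds on $\mathcal I$.
The map $\ct$ turns $\tr(g)$, $\det(g)$ and $U_t$ (for $t\in\cO_\fq$, $\fq\mid p$) into $\psi_1(g)+\psi_2(g)$, $\psi_1(g)\psi_2(g)$ and $\psi_1(t)$.

\subsection{Lifting to classical forms}

The next lemma is a version of the well-known density of classical forms. We include the proof because we need non-cuspidal forms and arbitrary $p$.

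\begin{lmm}\label{lift}
Let $\mathcal W$ be a discrete valuation ring which is finite over the Witt ring of $\overline{\mathbb F}_p$, and let $f$ be a function on $I_{j,m}(\fc)$ over $\mathcal W/p^m$.
For every sufficiently divisible $k$, the expansion of $f$ is congruent modulo $p^m$ to that of a classical $\fc$-polarized form of weight $k$ and level $\mu_{N\ell p^j}$.
If the constant terms of $f$ at all cusps of $I_{j,m}(\fc)$ vanish, this form can be taken cuspidal.
\end{lmm}

\begin{proof}
We use the toroidal and minimal compactifications of level $N\ell$ over $\mathcal W$ \cite{Ra,Ch,DP}, \cite[\S1]{KL}.
Let $\mathsf h$ be a lift of a power of the Hasse invariant, with expansion $\equiv1\bmod p^m$.
Its non-vanishing locus in the minimal compactification is an affine scheme $\mathrm{Spec}\,B_0$.

The scheme $I_{j,i}(\fc)$ extends to a finite \'etale cover of the ordinary locus of the toroidal compactification modulo $p^i$.
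By Koecher's principle, $R_i:=H^0(I_{j,i}(\fc),\cO)$ is therefore finite over $B_0/p^i$.
By the theorem on formal functions, its completion at a cusp is the ring of $q$-series over $\mathcal W/p^i$ invariant under a group of units.
This group fixes the constants and permutes the nonzero exponents freely, so invariant series lift to $\mathcal W/p^{i+1}$.
Away from the cusps the cover is finite over $\mathrm{Spec}\,B_0/p^i$.
Hence $R_{i+1}\to R_i$ is surjective.
So $R:=\varprojlim R_i$ is flat over $\mathcal W$ and finite over the $p$-adic completion $\widehat B_0$, and $R/p^m=R_m$. It is normal, since its special fiber is normal.

Lift $f$ to $\tilde f\in R$.
The constant terms map $R$ onto a product of copies of $\mathcal W$. So in the second case we may take $\tilde f$ vanishing at the cusps.

Let $B$ be the normalization of $B_0$ in the generic fiber of level $N\ell p^j$.
The elements of $B[1/p]$ are the quotients of classical forms by powers of $\mathsf h$.
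Away from the cusps, the rigid space of $R[1/p]$ is the open and closed part of that of $\widehat B[1/p]$ on which the level structure at $p$ lands in the canonical subgroup.
Both algebras are normal and finite over $\widehat B_0[1/p]$, so $R[1/p]$ is a direct factor of $\widehat B[1/p]$.
Extend $\tilde f$ by zero, and approximate it by an element of $B[1/p]$, taken in the ideal of the cusps in the second case.
Multiplication by a power of $\mathsf h$ gives the form.
\end{proof}

A form of level $M$ in our sense is a finite collection of $(y)$-polarized forms $f_y$, indexed by the classes in $C_{(M)}$, each invariant under $\tau\mapsto\epsilon\tau$ for the totally positive units $\epsilon\equiv1\bmod M$.
This invariance can be achieved by averaging over a group of order at most $2^n$, which costs only a bounded denominator. So Lemma \ref{lift} gives the following.

\begin{prp}\label{dense}
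\begin{enumerate}
\item[(i)] Let $a_0\in\cO_\Omega$ and $a\colon\A^\times\to\cO_\Omega$.
Assume, for each $m$, that $a\bmod p^m$ is invariant under the units $\equiv1\bmod N\ell p^j$ of $\widehat\cO$ for some $j$, and that for every $y$ the series $a_0+\sum a(\nu y)q^\nu\bmod p^m$ is the expansion of a function on some $I_{j',m}((y))$.
Then these series define an element of $\cV$.
\item[(ii)] The kernel of $\ct$ on $\cV$ is the closed span of the classical cusp forms.
\end{enumerate}
\end{prp}

\section{An Eisenstein series with constant term $\Theta(\lambda)$}

For $\fq\neq\fp$ and $x\in F_\fq^\times$ put
\[
\kappa_\fq(x):=\sum_{0\le j\le\ord_\fq x}(\chi\phi_\fq)(\varpi_\fq^j).
\]
For instance, $\kappa_\fq=\one_{\cO_\fq}$ if $\fq\mid\fn$, and $\kappa_\fq=(\ord_\fq+1)\one_{\cO_\fq}$ if $\fq=\fp_2,\dots,\fp_r$.
Fix an integer $d>1$ with $d\equiv1\bmod p\fn$.
This section is devoted to the following theorem.

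\begin{thm}\label{eis}
For every continuous homomorphism $\lambda\colon F_\fp^\times\to\Omega$ there is $f_\lambda\in\cV$ with
\[
a_0(y,f_\lambda)=\Theta(\lambda),\qquad a(y,f_\lambda)=2^nc_0\,w_\lambda(y_\fp)\prod_{\fq\neq\fp}\kappa_\fq(y_\fq),\qquad(\langle d\rangle-d^n)^2f_\lambda=0 .
\]
\end{thm}

\subsection{The series attached to a cocycle}

Let $\Delta$ act on functions of two variables by $(\gamma\Phi)(a,b):=\Phi(a/\gamma,\gamma b)$.
By a \emph{cocycle} we mean a family $\bm\Phi=(\Phi_1,\dots,\Phi_n)$ of continuous functions $F_\fp^2\to\cO_\Omega$, with compact supports contained in $\{ab\in\cO_\fp\}$, such that
\[
(\gamma_i-1)\Phi_j=(\gamma_j-1)\Phi_i\qquad(1\le i,j\le n).
\]
For $y\in\A^\times$ and $t\in\mathcal T$ we define functions on $F\times F$ by
\[
\Phi_i^{y,t}(a,b):=\Phi_i(y_\fp a,b)\,\phi_t(b)\prod_{\fq\neq\fp}\one_{\cO_\fq}(ay_\fq/t_\fq).
\]
For each $s=(s_1,\dots,s_n)\in\{\pm\}^n$ choose $\beta_s\in F^\times$ with sign vector $s$. We put
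\begin{multline}\label{series}
\mathcal E_y(\bm\Phi):=\sum_i\mu_{D_i}(\Phi_i(0,\cdot))\\
+\sum_{i,t,s}\sgn(\Nm\beta_s)\sum_{\substack{a,b\in F^\times\\ \sgn a=s}}D_i^{s_1}(b/\beta_s)\,\Phi_i^{y,t}(a,b)\,q^{ab}.
\end{multline}
Only totally positive exponents in $(y)^{-1}$ occur in the second line.
The coefficient of $q^\nu$ is a finite sum, because $a,b$ lie in lattices and $|a||b|=O(\Tr\nu)$ when $b$ lies in the cones.

\begin{prp}\label{geom}
For every cocycle $\bm\Phi$ and every $m$, the series $\mathcal E_y(\bm\Phi)\bmod p^m$ is the expansion of a function on some $I_{j,m}((y))$.
Moreover $\langle d\rangle\mathcal E_y(\bm\Phi)=d^n\mathcal E_y(\bm\Phi(d\,\cdot,d\,\cdot))$.
\end{prp}

We prove this in the next two subsections. First we deduce the theorem.

\begin{proof}[Proof of Theorem \ref{eis}]
We may assume that $\lambda$ has values in $\cO_\Omega$. Write $O=\cO_\fp$. On $(F_\fp^\times)^2$ put
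\[
\Upsilon(a,b):=\one_O(ab)\big(\lambda(a)\one_O(a)+\lambda(b)\one_{F_\fp-O}(b)\big),\qquad\Phi_i:=\Upsilon-\gamma_i\Upsilon .
\]
Explicitly,
\begin{align*}
\Phi_i(a,b)={}&\one_O(ab)\big(\lambda(a)\one_{O-\gamma_iO}(a)+\lambda(b)\one_{\gamma_i^{-1}O-O}(b)\big)\\
&+\lambda(\gamma_i)\one_{\gamma_iO}(a)\one_{\gamma_i^{-1}O}(b).
\end{align*}
This extends continuously to $F_\fp^2$ with compact support, so $\bm\Phi$ is a cocycle.
Since $\Phi_i(0,\cdot)=\gamma_iw_\lambda-w_\lambda$, the constant term of (\ref{series}) is $\Theta(\lambda)$.

Fix $\nu\gg0$ and put $x=\nu y_\fp$. We have
\[
\Upsilon(x/b,b)=w_\lambda(x)\one_{F_\fp-O}(b)+\Upsilon_0(b),
\]
where $\Upsilon_0$ has compact support in $F_\fp^\times$.
The contribution of $\Upsilon_0$ to the coefficient of $q^\nu$ consists of finite sums, and it vanishes by the first relation in (\ref{cones}).
The other term contributes only for $i=n$, through $w_\lambda(x)\one_{\pi^{-1}O-O}(b)$.
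By the second relation in (\ref{cones}), the coefficient of $q^\nu$ is therefore
\[
w_\lambda(x)\sum_{t\in\mathcal T}\sum_{b\in F^\times/E'}\one_{\pi^{-1}O-O}(b)\,(\chi\phi)(tb)\prod_{\fq\neq\fp}\one_{\cO_\fq}\big(\nu y_\fq/(t_\fq b)\big).
\]
Each fractional ideal occurs $2^n[E_+:E']$ times as $(tb)$, and $\ord_\fp b$ takes $e$ values.
So the coefficient equals $2^nc_0w_\lambda(\nu y_\fp)\prod_{\fq\ne\fp}\kappa_\fq(\nu y_\fq)$.

Now Propositions \ref{geom} and \ref{dense}-(i) give $f_\lambda$.
The function $\Phi_i(da,db)-\Phi_i(a,b)$ is invariant under $(a,b)\mapsto(da,db)$, and this gives the last formula.
\end{proof}

\subsection{A function on the Igusa tower}

Fix $y,t,m$. Put $\Lambda:=\cO_\Omega/p^m$ and $\Psi_i:=\Phi_i^{y,t}\bmod p^m$.
For integers $k,k'$ put
\[
\fa:=p^{-k}(t/y),\qquad\fb:=p^{-k}(t)^{-1},\qquad M:=N\ell p^{k'},
\]
and let $B_\ell$ be the $\ell$-part of $\fb/M\fb$.
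We call a function $\Psi\colon F\times F\to\Lambda$ \emph{admissible} if
\begin{itemize}
\item it is supported on $\fa\times\fb$ and periodic modulo $p^{k'}\fa\times M\fb$,
\item it vanishes when $b\in N\fb$,
\item its sum over each coset of $B_\ell$ is zero.
\end{itemize}
Choose $k$, and then $k'$, so large that $\pi\mid M$ and all $\Psi_i$ and $\gamma_j\Psi_i$ are admissible.
The second condition holds because $\fn$ and $N$ have a common prime factor. The third holds by the choice of $\phi_\fl$.

Let $S:=\varprojlim_jI_{j,m}((\fa\fb)^{-1})$, over $\Lambda$, and let $A_0$ be the universal abelian scheme tensored over $\cO$ with $\fa^{-1}$.
Put $T:=\Hom(\fa,\mathbb G_m)$, and write $\x^a$ $(a\in\fa)$ for its characters.
The level structure embeds $T[N\ell p^\infty]$ in $A_0$, and the Weil pairing identifies $A_0[M]/T[M]$ with $\fb/M\fb$.
Hence $A:=A_0/T[M]$ carries an $\cO$-linear embedding
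\[
P\colon\fb/M\fb\to A
\]
of a constant group, and an isomorphism of formal groups $\widehat A\cong\widehat T$ induced by the $M$-th power map.
At the standard cusp we have $A_0=T/q^{\fb}$, $A=T/q^{M\fb}$ and $P(b)=q^b$, where $\x^a(q^b)=q^{ab}$.

We now work over an affine scheme $\mathrm{Spec}\,R\to S$. Consider the closed subsets
\[
Z_j:=\bigcup_{b\notin N\fb}\big(P(b)+A[p^j]\big)
\]
of $A$. They miss the zero section and are stable under translation by $P(B_\ell)$, and $\gamma_i^{-1}(Z_j)\subset Z_{j'}$ for large $j'$.
Cohomology involving $Z$ will mean the direct limit over $j$, computed with functorial resolutions.
The polynomial ring $\mathcal A:=\Z[\gamma_1,\dots,\gamma_n]\subset\Z[\Delta]$ acts on it by pullback, and this action commutes with $B_\ell$.
We mark with a superscript $\circ$ the kernel of averaging over $B_\ell$. It is a direct summand, because $\ell\neq p$.

Translations act trivially on $H^*(A,\cO_A)$, so $R\Gamma(A,\cO_A)^\circ=0$.
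The local cohomology along $Z_j$ is concentrated in degree $n$.
Restriction to the zero section therefore gives a morphism
\begin{equation}\label{link}
H^n_Z(A,\cO_A)^\circ[1-n]\cong R\Gamma(A-Z,\cO_A)^\circ\longrightarrow R
\end{equation}
in the derived category of $\mathcal A$-modules, where each $\gamma_i$ acts on $R$ as $1$.

Choose an oriented $\Z$-basis $a_1,\dots,a_n$ of $\fa$, and let $\omega$ be the wedge product of the forms $d\log\x^{a_i}$.
Since $p$ is nilpotent, the functions $1-\x^{p^{k'}a_i}$ cut out the origin of $T$ as a set.
For admissible $\Psi$, let $\cl(\Psi)\in H^n_Z(A,\cO_A)^\circ$ be the class which is supported on the sections $P(-b)$ and is given there, after translation to $\widehat T$, by the generalized fraction
\begin{equation}\label{frac}
\frac{\sum_{a\in\fa/p^{k'}\fa}\Psi(a,b)\x^a}{(1-\x^{p^{k'}a_1})\cdots(1-\x^{p^{k'}a_n})}.
\end{equation}
Up to a fixed sign it is characterized by
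\[
\mathrm{Res}_{P(-b)}\big(\cl(\Psi)\x^{-a}\omega\big)=\Psi(a,b)\qquad(a\in\fa).
\]
For $\gamma=\gamma_j$, the trace of $\x^{-a}\omega$ along $\gamma$ is $\x^{-a/\gamma}\omega$ if $a\in\gamma\fa$, and is $0$ otherwise.
Also, as a set, $\ker\gamma$ is the union of the sections $P(b)$ with $b\in\gamma^{-1}M\fb$.
It follows that $\gamma^*\cl(\Psi)=\cl(\gamma\Psi)$ whenever $\Psi$ and $\gamma\Psi$ are admissible.

The augmentation ideal $J$ of $\mathcal A$ is presented by the generators $\gamma_i-1$ and the Koszul relations.
So the cocycle condition gives an $\mathcal A$-linear map
\begin{equation}\label{Jmap}
J\to H^n_Z(A,\cO_A)^\circ,\qquad\gamma_i-1\mapsto\cl(\Psi_i).
\end{equation}
Composing with (\ref{link}) and applying $H^0(\Z\otimes^{\mathbf L}_{\mathcal A}-)$, we obtain a homomorphism
\[
\Z\cong\Tor_n^{\mathcal A}(\Z,\Z)\cong\Tor_{n-1}^{\mathcal A}(\Z,J)\longrightarrow R.
\]
The image of $1$ is compatible with base change. It thus defines a function $g_t$ on $S$, which comes from a finite level $j$ by quasi-compactness.

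\begin{lmm}\label{qexp}
Up to a sign which does not depend on $\bm\Phi$, the $q$-expansion of $g_t$ is the contribution of $t$ to $\mathcal E_y(\bm\Phi)\bmod p^m$.
\end{lmm}

\begin{proof}[Proof of Proposition \ref{geom}]
Take the same $k$ for all $t$. By Lemma \ref{qexp}, the series $\mathcal E_y(\bm\Phi)\bmod p^m$ comes from a function on $I_{j,m}(p^{2k}(y))$.
Lift it by Lemma \ref{lift}, and apply $U_p^{2k}$, that is, discard the exponents outside $(y)^{-1}$.
This gives a $(y)$-polarized form with the same expansion modulo $p^m$.

Multiplying the $p$-part of the level structure by $d$ replaces $\x^a$ by $\x^{a/d}$ and $\omega$ by $d^{-n}\omega$. It also replaces $P(b)$ by $P(b/d)$ on the $p$-part of $\fb/M\fb$.
So it replaces $\cl(\Psi)$ by $d^n\cl(\Psi')$, where $\Psi'$ is obtained by scaling the $p$-components of both variables by $d$.
Since $d\equiv1\bmod p\fn$, this scaling affects only the factor at $\fp$. The second assertion follows.
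\end{proof}

\subsection{The $q$-expansion}

We prove Lemma \ref{qexp} in four steps.

\medskip
\noindent\emph{Step 1: passage to a real torus.}
A $q$-expansion is determined by its specializations $q^\nu\mapsto q^{\Tr(\theta\nu)}$, for the totally positive $\theta\in F$ with $\Tr(\theta\fa\fb)\subset\Z$.
Indeed, a general $\theta$ separates a given exponent from all the others.
Fix $\theta$, and keep the symbol $q^\nu$ for the specialization.
So $R=\Lambda((q))$ and $A^{\mathrm{an}}=T^{\mathrm{an}}/q^{M\fb}$.
The ring $R$ is a nilpotent thickening of a complete discretely valued field.
GAGA, and the acyclicity of products of open annuli, hold over $R$ by filtering by the powers of the maximal ideal of $\Lambda$.

Define $\mathrm{val}\colon T^{\mathrm{an}}\to F\otimes\R$ by $|\x^a|=|q|^{\Tr(\theta a\,\mathrm{val}(\x))}$.
It induces an $\cO$-equivariant map from $A^{\mathrm{an}}$ to $\Sigma:=(F\otimes\R)/M\fb$, with $\mathrm{val}(P(b))=b$.
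Put $\cL:=\mathrm{val}_*\cO_{A^{\mathrm{an}}}$; the higher direct images vanish.
Locally, a section of $\cL$ is a series $\sum_ac_a\x^a$ with $c_a\in R$, such that $\ord_q(c_a)+\Tr(\theta ax)\to\infty$ at each point $x$ of the open set.
The finite sets $Z_j':=\mathrm{val}(Z_j)$ do not contain $0$, and $R\Gamma(\Sigma,\cL)^\circ=0$ by GAGA.
The morphism (\ref{link}) factors through
\begin{equation}\label{trop}
R\Gamma(\Sigma-Z',\cL)^\circ\cong R\Gamma_{Z'}(\Sigma,\cL)^\circ[1].
\end{equation}

\medskip
\noindent\emph{Step 2: local cohomology of $\cL$.}
Let $x^0\in F\otimes\R$. We claim that $H^i_{x^0}(\cL)=0$ for $i\neq n$, and that the coefficients of the $\x^a$ give an injection
\[
H^n_{x^0}(\cL)\to\prod_{a\in\fa}H^n_{x^0}(R)=\prod_{a\in\fa}R .
\]
Use the coordinates $x_i=\Tr(\theta a_i(x-x^0))$, and cover the complement of $x^0$ by the sets $\{x_i\neq0\}$.
Then $R\Gamma_{x^0}(\cL)$ is the total complex of an $n$-cube. Its maps in the $i$-th direction restrict a section from $x_i\in\R$ to the two halves $x_i>0$ and $x_i<0$.
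Split each series into $2^n$ parts, according to whether each coordinate of $a$ in the basis $(a_i)$ is $\ge0$ or $<0$.
Consider the part where all are $\ge0$; the others are similar.
Such a series which converges for $x_i<0$ converges for all $x_i$, so restriction to $x_i<0$ is bijective.
After cancelling these isomorphisms, there remains only the module of such series on the orthant $\{x_1,\dots,x_n>0\}$, placed in degree $n$. This proves the claim.

Expanding (\ref{frac}) in geometric series on the orthants, we find that the image of $\cl(\Psi)$ in $H^n_{-b}(\cL)$ has the coefficients
\begin{equation}\label{coef}
\big(\Psi(a,b)q^{ab}\big)_{a\in\fa},
\end{equation}
up to a fixed sign.

\medskip
\noindent\emph{Step 3: an explicit chain map.}
Let $\mathcal P^i$ be the sheaf on $\Sigma$ of locally finite rational polyhedral chains of codimension $i$, taken modulo subdivision.
The complex $\mathcal P^\bullet$ is a resolution of $\Z$ with torsion-free stalks, so $\cL\otimes\mathcal P^\bullet$ is a resolution of $\cL$.
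For $C=[v_0,\dots,v_j]\in Q_j$, let $|C|$ and $\Pi(C)$ be the images, as oriented chains, of $\R_{\ge0}^{j+1}$ and $[0,M']^{j+1}$ under $(r_i)\mapsto\sum r_iv_i$.
They are zero if the $v_i$ are linearly dependent.

Let $\Psi$ lie in the $\mathcal A$-module generated by the $\Psi_i$.
It is supported on pairs with $a\in\fa$ and $ab\in\fa\fb$, with $b$ in a lattice.
Write $\Psi(0,\cdot)=\sum_\xi\Psi_\xi$ as in (\ref{CN}), and take $M'$ prime to $\ell$ with $\Psi_\xi(b+M'v_i)=\xi(M')\Psi_\xi(b)$ for all $i$. We define
\begin{multline}\label{chain}
\{\Psi,C\}:=\sum_\xi(1-\xi(M'))^{-j-1}\sum_b\Psi_\xi(b)\otimes\big(-b+\Pi(C)\big)\\
+\sum_s\sum_b\Big(\sum_{\sgn a=s}\Psi(a,b)q^{ab}\x^a\Big)\otimes\big(-b+\beta_s|C|\big).
\end{multline}
The first line is locally finite, and it is independent of $M'$ by the formula for a geometric sum.

To make sense of the second line, take a small ball $U$ around a point different from all the $-b$ which occur.
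Since the cones are rational, the chains $-b+\beta_s|C|$ have only finitely many different restrictions to $U$.
If such a chain meets $U$, then for $x\in U$ the vector $x+b$ is bounded away from $0$ and lies in a fixed closed cone inside the open orthant of sign $s$.
Hence $\Tr(\theta a(x+b))\ge\varepsilon|a||x+b|$ for some $\varepsilon>0$ and all $a$ of sign $s$.
So the total coefficient of each restriction converges in $\cL(U)$.

The expression (\ref{chain}) is invariant under $M\fb$. Thus $\{\Psi,C\}$ belongs to $\Gamma(\Sigma-Z',\cL\otimes\mathcal P^{n-1-j})^\circ$. It satisfies
\[
\gamma^*\{\Psi,C\}=\{\gamma\Psi,\gamma^{-1}C\},\qquad\partial\{\Psi,C\}=-\{\Psi,\partial C\},
\]
where the last term is $0$ for $j=0$, because the points $-b$ have been removed.
The first identity is the substitution $(a,b)\mapsto(a/\gamma,\gamma b)$.
The second is clear for the cones. For the parallelepipeds, each pair of opposite faces produces one factor $\xi(M')-1$.

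Let $\gamma$ act on $J\otimes Q_\bullet$ by $\gamma\otimes\gamma^{-1}$, and send $\gamma_i-1\in J$ to $\Psi_i$.
Up to the usual signs, (\ref{chain}) defines a morphism
\begin{equation}\label{expl}
J[1-n]\simeq(J\otimes Q_\bullet)[1-n]\longrightarrow R\Gamma(\Sigma-Z',\cL)^\circ .
\end{equation}
By (\ref{trop}) and Step 2, the target has cohomology only in degree $n-1$. So such a morphism is determined by the induced map $J\to H^n_{Z'}(\cL)$.
Near $-b$, the coefficient of $\x^a$ in $\{\Psi,[1]\}$ is a $1$-chain whose boundary is $-\Psi(a,b)q^{ab}$ times the point $-b$. This holds for $a=0$ as well.
Comparing with (\ref{coef}), we conclude that (\ref{expl}) agrees, up to a fixed sign, with the morphism induced by (\ref{Jmap}).

\medskip
\noindent\emph{Step 4: evaluation at the origin.}
The inclusion of stalks $\cL_0\to\cL_0\otimes\mathcal P^\bullet_0$ has an $\mathcal A$-linear retraction: take the multiplicity of an $n$-dimensional chain at $\delta e_1$ for small $\delta>0$.
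Let $\mathrm{ev}$ be this retraction followed by the substitution $\x=1$.
Then the composite of (\ref{Jmap}) and (\ref{link}) is represented, up to sign, by the map $J\otimes Q_{n-1}\to R$ given by $\mathrm{ev}\{\Psi,C\}$.

The coinvariants of $J\otimes Q_\bullet$ form the complex $J\otimes_{\mathcal A}Q_\bullet$, which computes $\Tor^{\mathcal A}_*(\Z,J)$.
The cube $\square(\gamma_1,\dots,\gamma_n)$ is a fundamental cycle of $\Delta$, and its boundary is $\pm\sum_i(\gamma_i-1)D_i$.
So $\sum_i(\gamma_i-1)\otimes D_i$ generates $\Tor_{n-1}^{\mathcal A}(\Z,J)$, and the value of $g_t$ is
\[
\pm\sum_i\mathrm{ev}\{\Psi_i,D_i\}.
\]
The multiplicity of $-b+\beta_s|C|$ at $\delta e_1$ is $\sgn(\Nm\beta_s)C^{s_1}(b/\beta_s)$, and that of $-b+\Pi(C)$ is $\Pi^+(b)$.
By (\ref{CN}), we obtain the contribution of $t$ to (\ref{series}). \qed

\section{The case when a finite place splits completely}

In \S\S\ref{const}, \ref{ribet} we fix a complex conjugation $\tau_0\in\cG$.

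\subsection{Hecke operators and constant terms of $f_\lambda$}\label{const}

\begin{lmm}\label{hecke}
Let $\lambda\neq0$. Put $\lambda_1:=\lambda$ and $\lambda_i:=\ord_{\fp_i}$ for $2\le i\le r$.
\begin{enumerate}
\item[(i)] For $g\in\cG$ we have $\tr(g)f_\lambda=(1+\chi(g))f_\lambda$ and $\det(g)f_\lambda=\chi(g)f_\lambda$.
\item[(ii)] The $\Omega$-space generated by $f_\lambda$ under the operators $U_t$ at the primes above $p$ is free of rank one over
\[
\mathcal R:=\Omega[\varepsilon_1,\dots,\varepsilon_r]/(\varepsilon_1^2,\dots,\varepsilon_r^2).
\]
Here $U_t$ acts as $1+\lambda_i(t)\varepsilon_i$ for $t\in\cO_{\fp_i}$, and as $1$ at the other primes above $p$.
\item[(iii)] The form $f_\lambda$ is killed by the following operators, which come from the group algebra of $G^p$:
\begin{equation}\label{kir}
(1-V_\fq U_{\varpi_\fq})(U_t-\kappa_\fq(t))\qquad(\fq\mid N\ell,\ 0\neq t\in\cO_\fq).
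\end{equation}
\end{enumerate}
\end{lmm}

\begin{proof}
An element of $\cV$ which is killed by $(\langle d\rangle-d^n)^2$ and has only constant terms is zero.
So (i) and (ii) can be checked on the coefficients $a(y,\cdot)$ with $y$ integral. Then (ii) follows from Theorem \ref{eis}.

For (i), take a sequence of primes $\fq\nmid N\ell p\,(y)$ whose Frobenius elements tend to $g$.
We have $a(y,T_\fq f_\lambda)=a(y\varpi_\fq,f_\lambda)=(1+\chi(\fq))a(y,f_\lambda)$, and we pass to the limit.
The formula for $\det$ follows from $2\det(g)=\tr(g)^2-\tr(g^2)$.

Finally, $1-V_\fq U_{\varpi_\fq}$ removes the terms $a_0(y,\cdot)$ and the coefficients $a(y,\cdot)$ with $y_\fq\notin\cO_\fq^\times$. This gives (iii).
\end{proof}

If $\fp_1,\dots,\fp_r$ are all the primes above $p$, we need one more family of forms.
For $k=1+2p(p-1)x$ with $x\in\mathbb N$, let $E_k^0$ be the classical Eisenstein series of weight $k$ with coefficients $\sum_{\fa\fb=(y)}\Nm\fa^{k-1}\chi(\fb)$. Here and in the next formula $\chi$ is taken primitive. Put
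\[
E_k:=\prod_{\fq\mid p}(1-\Nm\fq^{k-1}V_\fq)\cdot(1-\ell\chi(\fl)V_\fl)\prod_{\fq\mid\fn}(1-\chi(\fq)V_\fq)\,E_k^0 .
\]
Then $\rho_{E_k}=\chi\oplus\chi_{\mathrm{cyc}}^{k-1}$, and the operators $U_t$ above $p$ fix $E_k$. So we put $\eta_{E_k}:=1$.

\begin{prp}\label{half}
Assume that $\lambda\ne0$ and $\Theta(\lambda)=0$.
Then $f_\lambda$ lies in the closed span of the cuspidal eigenforms in the image of $\lim U_p^{j!}$ and, when they are defined, the forms $E_k$.
\end{prp}

\begin{proof}
Let $\mathcal I_1$ and $\mathcal I_\chi$ be the spaces of $\varphi\in\mathcal I$ which are killed by the operators (\ref{kir}), and on which $(\psi_1,\psi_2)$ acts as $(1,\chi)$ and $(\chi,1)$ respectively.
Each has dimension at most one.
Indeed, by (\ref{ind}) it lies in a restricted tensor product of principal series. These are irreducible, because $\chi$ has finite order.
At $\fq\nmid N\ell$ the vector is spherical.
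At $\fq\mid N\ell$ its function in the Kirillov model is supported on $\cO_\fq$, and (\ref{kir}) forces it to be proportional to $\kappa_\fq$.

For the moment let $\lambda\neq0$ be arbitrary.
Decompose $\ct(f_\lambda)=\varphi_++\varphi_-$ according to the sign of $\psi_1(\tau_0)$.
On $\varphi_\pm$ we have $2\psi_1(g)=\tr(g)\pm\tr(\tau_0g)$.
So Lemma \ref{hecke} gives $\varphi_+\in\mathcal I_1$ and $\varphi_-\in\mathcal I_\chi$.
For all ideles $y$ with trivial $p$-component we have
\[
\Theta(\lambda)=a_0(y,f_\lambda)=\varphi_+(1)+\chi(y)\varphi_-(1),
\]
and therefore $\varphi_+(1)=\Theta(\lambda)$.
Since $\Theta(\ord_\fp)\neq0$, evaluation at $1$ is injective on $\mathcal I_1$.
Hence, under our assumption, $\ct(f_\lambda)\in\mathcal I_\chi$.

Suppose that some $\fq\mid p$ is not among the $\fp_i$. For $t\in\cO_\fq$, the operator $U_t$ acts on $\ct(f_\lambda)$ both as $1$ and as $\chi(t)$. So $\ct(f_\lambda)=0$.

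Otherwise we use the forms $E_k$.
The term $a_0(y,E_k^0)$ is a constant multiple of $\chi(y)$, and it vanishes if $\chi$ is ramified at a finite prime. Since $\fn\neq(1)$, we get $a_0(y,E_k)=0$.
Thus $E_k=\sum_{j\ge0}x^jE^{(j)}$, where the $E^{(j)}$ are bounded expansions which tend to $0$.
Since $\mathbb N$ is dense in $\Z_p$, each $E^{(j)}$ lies in the closed span of the $E_k$.

We have $\ct(E_k)\neq0$. Indeed, $\ct$ is injective on Eisenstein series of weight $k$ and level prime to $p$, and the operators at $p$ multiply $\ct$ by $\prod_{\fq\mid p}(1-\Nm\fq^{k-1})$.
Let $j$ be minimal with $\ct(E^{(j)})\neq0$.
The function $\ct(E_k)$ is an eigenvector of $\psi_1,\psi_2$, and it satisfies relations of the form (\ref{kir}).
The constants in these relations are power series in $x$, and at $x=0$ they are the constants defining $\mathcal I_\chi$.
So $\ct(E^{(j)})$ spans $\mathcal I_\chi$. Hence $\ct$ kills the difference of $f_\lambda$ and a multiple of $E^{(j)}$.

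In both cases we conclude by Proposition \ref{dense}-(ii), after applying the projector $\lim U_p^{j!}$. This projector fixes $f_\lambda$ by Lemma \ref{hecke}-(ii).
\end{proof}

\subsection{Proof of Theorem \ref{KYt}}\label{ribet}

We embed $K$ in $K_\fP=F_\fp$, and put
\[
\mathrm{Reg}(\lambda):=\frac1h\sum_{\sigma\in\Gal(K/F)}\chi(\sigma)\lambda(\alpha^\sigma).
\]
Note that $\mathrm{Reg}(\ord_\fp)=1$.

\begin{prp}\label{vanish}
If $\Theta(\lambda)=0$, then $\mathrm{Reg}(\lambda)=0$.
\end{prp}

\begin{proof}
We may assume that $\lambda\neq0$.

\emph{The Hecke algebra.}
Let $f$ run over the eigenforms in Proposition \ref{half}, and let $\Omega_f$ be a finite extension of $\Omega$ over which $\rho_f$ and $\eta_f$ are defined.
Let $\mathbb T\subset\prod_f\cO_{\Omega_f}$ be the closed $\cO_\Omega$-subalgebra generated by the values of $\tr$, $\det$ and $\eta:=(\eta_f)_f$.
It is compact. It acts on the closed span of the forms $f$ by operators of norm at most $1$, continuously on each vector.
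By Lemma \ref{hecke}, its action on $f_\lambda$ gives a continuous homomorphism $\mathbb T\to\mathcal R$ with
\[
\tr\mapsto1+\chi,\qquad\det\mapsto\chi,\qquad\eta|_{F_{\fp_i}^\times}\mapsto1+\varepsilon_i\lambda_i,
\]
and with $\eta|_{F_\fq^\times}\mapsto1$ for the other $\fq\mid p$.

A commutative profinite ring is a product of local rings, and our homomorphism factors through one of them. We keep only the forms $f$ which belong to this factor.
Then the image of the subgroup $\cG_K=\ker\chi$ under $\rho:=(\rho_f)_f$ is a pro-$p$ group. It is topologically finitely generated, by class field theory.
Hence so is $\rho(\cG)$.
For $2\times2$ matrices we have $x^2=\tr(x)x-\det(x)$ and
\[
xy+yx=\tr(x)y+\tr(y)x+\tr(xy)-\tr(x)\tr(y).
\]
So the $\mathbb T$-span of the ordered products of distinct generators is a compact algebra containing $\rho(\cG)$.
Thus the $\mathbb T$-span of $\rho(\cG)$ is a finitely generated module.

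\emph{A faithful module.}
Choose bases with $\rho_f(\tau_0)=\mathrm{diag}(1,-1)$, and write $\rho=(\rho_{ij})$.
The functions $2\rho_{11}$ and $2\rho_{22}$ are $\tr(g)\pm\tr(\tau_0g)$. They have values in $\mathbb T$, and their images in $\mathcal R$ are $2$ and $2\chi$.
We define a function $\beta\colon\cG\to\prod_f\Omega_f$ and elements $x_\fq\in\prod_f\Omega_f$ $(\fq\mid p)$, one component at a time.
For each $f$ and $\fq$, take a nonzero row vector $(u_\fq,u_\fq')$ on which $\rho_f|_{\cG_\fq}$ acts from the right by $\eta_f$.
\begin{itemize}
\item If $f$ is cuspidal and all $u_\fq$ are nonzero, put $\beta:=\rho_{12}$ and $x_\fq:=u_\fq'/u_\fq$. Here $\beta\neq0$, because $\rho_f$ is irreducible.
\item Otherwise $\eta_f=\rho_{22}$ on $\cG_{\fq_0}$ for some $\fq_0\mid p$. (For $E_k$, both characters are trivial there.) Put $\beta:=0$, $x_{\fq_0}:=1$, and $x_\fq:=0$ for $\fq\neq\fq_0$.
\end{itemize}
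In both cases
\begin{equation}\label{coc}
\begin{gathered}
\beta(gg')=\rho_{11}(g)\beta(g')+\beta(g)\rho_{22}(g'),\qquad\beta(\tau_0)=0,\\
\beta(g)=(\eta(g)-\rho_{22}(g))x_\fq\qquad(g\in\cG_\fq).
\end{gathered}
\end{equation}
The $\mathbb T$-module $B$ generated by $\beta(\cG)$ and the $x_\fq$ is finitely generated.
It is faithful, since each of its components is nonzero.
So its Fitting ideal is zero, and so is the Fitting ideal of the $\mathcal R$-module $\overline B:=B\otimes_{\mathbb T}\mathcal R$.

From now on we view $\beta$ as a continuous map to the finite-dimensional space $\overline B$.
By (\ref{coc}), its restriction to $\cG_K$ is a homomorphism, and
\begin{equation}\label{conj}
\beta(gg'g^{-1})=\chi(g)^{-1}\beta(g')\qquad(g\in\cG,\ g'\in\cG_K).
\end{equation}
We regard it as a homomorphism on the idele class group of $K$.
It is unramified outside $p$, because $\overline B$ is a $p$-adic vector space.
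If $\fq\mid p$ is not among the $\fp_i$, then $\beta=(1-\chi)x_\fq$ on $\cG_\fq$, so it vanishes at all places of $K$ above $\fq$.
Let $\fP_i$ be the prime of $K$ determined by our choice of $\cG_{\fp_i}$, where we take $\fP_1=\fP$. Then
\begin{equation}\label{loc}
\beta(t)=\lambda_i(t)\varepsilon_ix_{\fp_i}\qquad(t\in K_{\fP_i}^\times=F_{\fp_i}^\times).
\end{equation}

\emph{Generators.}
The elements $x_{\fp_1},\dots,x_{\fp_r}$ generate $\overline B$.
To see this, pass to the quotient by the submodule which they generate.
There $\beta|_{\cG_K}$ is everywhere unramified, so it vanishes by the finiteness of the class number.
Then $\beta$ is a cocycle of a finite group, hence of the form $(1-\chi)x$, and $\beta(\tau_0)=0$ gives $\beta=0$.
For the remaining $\fq\mid p$ we have $(1-\chi)x_\fq=0$ on $\cG_\fq$, so $x_\fq=0$. Thus the quotient is zero.

\emph{Relations.}
Let $\alpha_j$ generate a positive power $\fP_j^{h_j}$, with $\alpha_1=\alpha$ and $h_1=h$.
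The homomorphism $\beta$ kills the principal idele $\alpha_j$.
By (\ref{conj}) and (\ref{loc}), the place $\sigma^{-1}\fP_i$ contributes $\chi(\sigma)\lambda_i(\alpha_j^\sigma)\varepsilon_ix_{\fp_i}$. Hence
\[
\sum_{i=1}^rm_{ij}\varepsilon_ix_{\fp_i}=0,\qquad m_{ij}:=\sum_{\sigma\in\Gal(K/F)}\chi(\sigma)\lambda_i(\alpha_j^\sigma).
\]
The determinant $\det(m_{ij})\varepsilon_1\cdots\varepsilon_r$ of these relations lies in the Fitting ideal of $\overline B$, which is zero. So $\det(m_{ij})=0$.
For $i\ge2$ we have $m_{ij}=h_i\delta_{ij}$. Therefore $m_{11}=h\,\mathrm{Reg}(\lambda)$ vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{KYt}]
Both $\Theta$ and $\mathrm{Reg}$ are linear in $\lambda$, and $\Theta(\ord_\fp)\neq0$.
Apply Proposition \ref{vanish} to $\lambda-\frac{\Theta(\lambda)}{\Theta(\ord_\fp)}\ord_\fp$. This gives
\[
\Theta(\lambda)=\Theta(\ord_\fp)\,\mathrm{Reg}(\lambda)
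\]
for every $\lambda$. For $\lambda=\log_p\circ\,\iota$ this is (\ref{KYf}), by Proposition \ref{Theta}.
\end{proof}

\subsection{Proof of Theorem \ref{main} and consequences}

\begin{proof}[Proof of Theorem \ref{main}]
If $v$ is real, the fiber of the Artin map over $\sigma$ is stable under $c\mapsto cc_v$. We sum Theorem \ref{old} over this fiber and divide by $2$.

Let $v=\fq$ be finite. Then $H\subset H_{\ff_0}$.
We apply Proposition \ref{known}-(ii) repeatedly, to pass from $\ff$ to $\ff_0$.
The fiber over $\sigma$ in $C_{\ff_0}$ is stable under $c\mapsto c[\fq]^{-1}$.
So the terms $X(c,\iota)-X(c[\fq]^{-1},\iota)$ cancel, up to the units in Proposition \ref{known}-(i).
What remains is
\[
\frac{\zeta_{\ff_0}(0,\sigma)}{h_+}\log\iota(\pi_\fq)+\frac1{m'}\log\iota(\epsilon),
\]
where $\epsilon\in E_+$ and $m'$ do not depend on $\iota$. This has the form $\frac1m\log\iota(u)$.
The same computation, with the same $\epsilon$ and $m'$, applies to $X_p$ when $\fp_\iota\mid\ff_0$. This proves (i) and (ii).

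Finally let $\fp_\iota=v$, and let $\chi$ be a character of $\Gal(H/F)$, taken modulo $\ff_0$.
By (i) and Proposition \ref{known}-(iii),
\[
\sum_\sigma\chi(\sigma)\big(X_p(\sigma,\iota)-[X(\sigma,\iota)]_p\big)=Y_p(\chi,\iota),\qquad[X(\sigma,\iota)]_p=\tfrac1m\log_p\iota(u).
\]
We claim that (\ref{KYf}) holds for every such $\chi$, with $H$ in place of $K$.
For totally odd $\chi$, this follows from Theorem \ref{KYt} by taking the norm of $\alpha$ to $K$.
For the other $\chi$, the left side vanishes by Proposition \ref{known}-(iv).
The right side vanishes too: either $L(0,\chi)=0$, or $F=\Q$ and $\chi=1$, in which case the sum is $\log_p(\pm p^h)=0$.
Fourier inversion on $\Gal(H/F)$ now gives (iii).
\end{proof}

\begin{crl}
\begin{enumerate}
\item[(i)] Let $\exp_p\colon\C_p\to\C_p^\times$ be a homomorphism extending the exponential series.
If some place dividing $\ff\infty$ splits completely in $H$, then $\exp_p(X_p(\sigma,\iota))$ is algebraic for all $\sigma$ and all $p,\iota$ with $\fp_\iota\mid\ff$.
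\item[(ii)] Dasgupta's formula {\rm\cite[Conjecture 3.21]{Da}}, with one smoothing prime as in {\rm\cite[\S4]{Ka3}}, holds up to a root of unity without the assumption {\rm(\ref{star})}.
\end{enumerate}
\end{crl}

\begin{proof}
The number $\exp_p(\log_pz)$ differs from $z$ by a root of unity and a rational power of $p$. So (i) follows from Theorem \ref{main}.

For (ii), let $u_\eta(\fb)$ be Dasgupta's element, let $\sigma_\fb$ be the Artin symbol of $\fb$, and let $\zeta_\eta$ be the smoothed partial zeta function of $H/F$.
By \cite[Corollary 1]{Ka3}, Conjecture \ref{KYc} implies
\[
u_\eta(\fb)^h\equiv\prod_\tau(\alpha^{\sigma_\fb\tau})^{\zeta_\eta(0,\tau^{-1})}\mod\ker\log_p .
\]
Both sides have valuation $h\,\zeta_\eta(0,\sigma_\fb)$ at $\fP$, so their quotient is a root of unity.
\end{proof}

\begin{rmk}
Theorem \ref{main} leaves out one sum, namely the Archimedean sum $X(\sigma,\iota)$ with $\iota=v$ real.
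By (i), the algebraicity of its exponential is equivalent to that of $\exp(\zeta_\ff'(0,\sigma))$, which is a part of Stark's conjecture.
Radchenko and Wheeler \cite{RW} proved this for real quadratic fields. Our method says nothing about it.
Nor does it determine the root of unity in Dasgupta's formula, which the logarithmic invariants $X_p$ cannot detect.
\end{rmk}

\end{document}
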